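\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\inner}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}

\begin{document}
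\title[A multiplicative character for free group factors]{A multiplicative character on the second $K$-group of the free group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\textbf{Abstract}}
We show that the second algebraic $K$-group of a free group factor has infinite rank, even modulo the Loday symbols of commuting normal elements, although all Connes--Karoubi characters vanish on it. The classes are detected by a character built from two derivations. We obtain the derivations by bounding the free entropy dimension in terms of the first $L^2$-Betti number of the von Neumann algebra. This also shows that the Connes--Shlyakhtenko Betti number of a free group factor is not zero.

\tableofcontents

\section{Introduction}
The multiplicative characters of A. Connes and M. Karoubi are numerical invariants of the algebraic $K$-theory of a Banach algebra $A$. They come from the relative Chern character
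\[
\ch^{\rel}:K_n^{\rel}(A)\to HC_{n-1}(A),
\]
which takes values in continuous cyclic homology, \cite{CK,Kar}. In \cite{Kaad}, J. Kaad evaluated them on Loday products of exponentials in a commutative algebra. For an odd $2$-summable Fredholm module $(F,H)$ with projection $P$ the answer is
\[
M_F([e^a]*[e^b])=-\Tr[PaP,PbP]\in\cc/2\pi i\zz .
\]
Behind such a calculation lies the question of how much of the $K$-theory of an operator algebra is reached by symbols and by continuous cyclic homology. See \cite{Ros} for a survey.

Von Neumann factors are a natural test case. The unitary and general linear groups of an infinite factor are acyclic, \cite{HM}. For a factor $M$ of type II$_1$, the trace computes $K_0(M)$. The group $K_1(M)$ is computed by the Fuglede--Kadison determinant, which is derived from the relative Chern character in degree one, \cite{FH,LR}. In degree two every continuous cyclic cocycle pairs trivially with $K$-theory (Theorem \ref{cont}). One might therefore expect that $K_2(M)=0$, and as far as we know no II$_1$ factor with $K_2(M)\neq0$ has been exhibited. The aim of this paper is to show that the expectation is false, and that the obstruction is free entropy.

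Let $K_2^{\sym}(M)\subseteq K_2(M)$ be the subgroup generated by the $K_2$-groups of the commutative $C^*$-subalgebras of the matrix algebras over $M$. It contains the Loday symbols of all commuting normal invertible elements. Our main result is that
\begin{equation}\label{eq:main}
\dim_\QQ\big(K_2(M)/K_2^{\sym}(M)\big)\otimes\QQ=\infty
\end{equation}
for every II$_1$ factor $M$ with a finite generating tuple of free entropy dimension $\delta_0>1$. In particular \eqref{eq:main} holds for the free group factors $L\ff_n$, $2\leq n<\infty$. The classes we find are neither sums of such symbols nor visible to any Connes--Karoubi character. They come from the unitary group, which thus has a Schur multiplier of infinite rank.

The classes are detected by a different kind of character. Let $\U$ be the algebra of operators affiliated with $M\bar\otimes M^{\op}$. Two derivations $\partial,\partial':M\to\U$ give a homomorphism
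\[
\chi_{\partial,\partial'}:K_2(M)\to\U,\qquad
[g|h]\mapsto\inner{g^{-1}\,\partial g,\ \partial'h\,h^{-1}} .
\]
The formula is modelled on Goldman's symplectic form on representations of surface groups, \cite{Gol}. The difficulty is to find derivations which are defined on all of $M$ and are not inner. By a theorem of S. Popa and S. Vaes they cannot be continuous from the norm topology to the measure topology, \cite{PV}. They are measured by the first $L^2$-Betti number $\beta_1^{(2)}(M)$ of A. Connes and D. Shlyakhtenko, \cite{CS,Thom}. Whether this number is non-zero for the free group factors was left open in \cite{CS}, and we are not aware of any II$_1$ factor for which it was known to be non-zero.

Our second result settles this problem. For every finite self-adjoint tuple $x$ generating a tracial von Neumann algebra $M$ we prove that
\begin{equation}\label{eq:betti}
\delta_0(x)\leq 1-\beta_0^{(2)}(M)+\beta_1^{(2)}(M).
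\end{equation}
Thus $\beta_1^{(2)}(L\ff_n)\geq n-1$. In fact Voiculescu's free difference quotients extend from the polynomials in a semicircular system to derivations on the whole factor. We then prove \eqref{eq:main} for every II$_1$ factor with $\beta_1^{(2)}(M)>0$.

When $M$ is replaced by the $*$-algebra generated by $x$, the inequality \eqref{eq:betti} is due to Connes and Shlyakhtenko, whose proof goes through the non-microstates dimension and \cite{BCG}. K. Jung obtained bounds of this type from the Jacobian of the relations satisfied by $x$, \cite{Jung2}; see also \cite{Shl,HJK}. These results do not pass to $M$. Each further tuple $y$ in $M$ brings new relations $P(x,y)=0$, and one must show that they do not constrain the derivative of $x$.

Let us explain how this is done. In a matrix model, the tuples $x$ whose derivative is constrained are critical values of the projection $(x,y)\mapsto x$ on the variety $P=0$. So we need a Sard theorem. Since the relations hold only approximately and the size of the matrices tends to infinity, it must be quantitative, with constants that grow at most exponentially in the dimension. Quantitative Sard theorems go back to Y. Yomdin, \cite{YC}. We prove the version we need in Section \ref{sard}. It uses B\'ezout's theorem and the fact that a conormal variety is isotropic, the same fact that underlies the microlocal Bertini--Sard theorem, \cite{KS}. The inequality \eqref{eq:betti} follows in Section \ref{deriv}.

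The character is constructed in Section \ref{char} and calculated in Section \ref{calc}. A long product of commutators in a II$_1$ factor can be rewritten as a product of eight commutators. The two expressions define a class in $K_2$. The long one contributes a form of large rank to the character, and the short one is unable to cancel it.

We do not determine $K_2(L\ff_n)$ completely, and we do not decide whether $K_2$ vanishes for the hyperfinite factor. The recently announced isomorphism of the free group factors, \cite{OAI}, is not used. Combined with \eqref{eq:betti} it gives $\beta_1^{(2)}(L\ff_n)=\infty$.

We start by fixing notation for ranks, derivations and microstates.

\section{A preliminary on ranks, derivations and free entropy}
Throughout, $M$ is a von Neumann algebra with a faithful normal tracial state $\tau$.

\subsection{The affiliated operators}\label{rank}
Put $\E=M\bar\otimes M^{\op}$, with the trace $\tau\otimes\tau$, which we again denote by $\tau$. Let $\U$ be the $*$-algebra of operators affiliated with $\E$. It is a von Neumann regular ring, and it is self-injective, \cite{Berb}.

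For $T\in M_n(\E)$ we write $\Tr(T)=\sum_i\tau(T_{ii})$. The rank $\rk(T)$ of a matrix over $\U$ is the trace of its range projection. The rank is subadditive, it satisfies $\rk(ST)\leq\min(\rk S,\rk T)$, and it vanishes only at $0$. For matrices over $\E$ we have
\[
\rk(T)=\sup_{\varepsilon>0}\Tr\big(T^*T(T^*T+\varepsilon)^{-1}\big).
\]
Hence the rank is lower semicontinuous in norm. Also $\rk(T)\geq\Tr(T^*T)$ when $\|T\|\leq1$. If $e\in M_n(\E)$ is a projection, the module $e\,\U^n$ has dimension $\Tr(e)$. For the dimension of arbitrary modules we refer to \cite[Chapters 6 and 8]{Luck}.

\subsection{The values of derivations on a tuple}\label{values}
We regard $\U$ as an $M$-bimodule by $a\cdot\xi\cdot b=(a\otimes b^{\op})\xi$. A \emph{derivation} is a $\cc$-linear map $\partial:M\to\U$ with $\partial(ab)=a\cdot\partial b+\partial a\cdot b$. No continuity is assumed. For a self-adjoint tuple $x=(x_1,\ldots,x_n)$ in $M$ we put
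\[
\Der_x=\{(\partial x_1,\ldots,\partial x_n)\ :\ \partial\text{ a derivation}\}\subseteq\U^n .
\]
This is a right $\U$-module of columns.

By a \emph{system of relations} for $x$ we mean a self-adjoint tuple $y=(y_1,\ldots,y_m)$ in $M$ together with self-adjoint noncommutative polynomials $P=(P_1,\ldots,P_k)$ such that $P(x,y)=0$. The derivative of a monomial $w$ with respect to a variable $Z$ is $\sum_{w=aZb}a\otimes b^{\op}$. Evaluating the derivatives of $P$ at $(x,y)$ gives matrices
\[
A=\partial_xP\in M_{k\times n}(\E),\qquad B=\partial_yP\in M_{k\times m}(\E).
\]
Let $q\in M_k(\E)$ be the projection onto $\ker B^*$, and define
\[
\sigma(y,P)=\rk(qA).
\]

\begin{lemma}\label{constraints}
There is a projection $e\in M_n(\E)$ such that $\Der_x=e\,\U^n$, and
\[
\dim\Der_x=n-\sup\sigma(y,P),
\]
the supremum being taken over all systems of relations for $x$. Moreover,
\begin{equation}\label{eq:delta}
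\sup_x\dim\Der_x=1-\beta_0^{(2)}(M)+\beta_1^{(2)}(M).
\end{equation}
\end{lemma}
\begin{proof}
Present $M$ as a quotient of the free $*$-algebra on self-adjoint variables, one for each $x_i$ and one for each self-adjoint element of $M$. The kernel is spanned by self-adjoint polynomials. Let $V$ be the free left $\U$-module on the variables, divided by the submodule generated by the gradients of these polynomials. The derivations are exactly the $\U$-linear maps $V\to\U$.

Let $V_x\subseteq V$ be generated by the classes $dx_i$ of the first $n$ variables. Write $V_x=\U^{1\times n}/R$. A row $\lambda$ belongs to $R$ if and only if $\lambda=\mu A$ and $\mu B=0$ for some system of relations and some row $\mu$ over $\U$. The condition $\mu B=0$ means that $\mu=\mu q$. Thus $R$ is the directed union of the modules
\[
\U^{1\times k}qA=\U^{1\times n}f_{y,P},
\]
where $f_{y,P}$ is the right support projection of $qA$. Its trace is $\sigma(y,P)$. Since $\U$ is self-injective, every $\U$-linear map $V_x\to\U$ extends to $V$. Hence $\Der_x$ is the set of columns annihilated by $R$. The first claim follows, with $e=1-\sup f_{y,P}$.

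The same description gives $\dim V_x=\Tr(e)$. As $V$ is the directed union of the modules $V_x$, the left side of \eqref{eq:delta} is $\dim V$. Now $V=\U\otimes_{M\otimes M^{\op}}\Omega$, where $\Omega$ is the kernel of the multiplication $M\otimes M^{\op}\to M$. So there is an exact sequence
\[
0\to\Tor_1^{M\otimes M^{\op}}(\U,M)\to V\to\U\to\Tor_0^{M\otimes M^{\op}}(\U,M)\to0 .
\]
The Betti numbers of \cite{CS} are the dimensions of these Tor groups with $\E$ in place of $\U$. This makes no difference, because $\U\otimes_\E-$ is exact and preserves dimension, \cite[Chapter 8]{Luck}.
\end{proof}

For a II$_1$ factor we have $\beta_0^{(2)}(M)=0$, \cite{CS}.

\subsection{The free entropy dimension}
Let $M_N^{\sa}$ denote the self-adjoint $N\times N$ matrices. We give tuples of such matrices the Euclidean norm $|a|^2=\sum_i\tr(a_i^2)$, where $\tr$ is the normalized trace. Fix $R>\max\|x_i\|$. The microstate space $\Gamma_R(x;l,N,\delta)$ consists of the $a\in(M_N^{\sa})^n$ with $\|a_i\|\leq R$ whose moments of order at most $l$ are within $\delta$ of those of $x$.

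Let $p_\varepsilon(\Gamma)$ be the largest number of disjoint open $\varepsilon$-balls with centres in $\Gamma$. By \cite{Jung1}, Voiculescu's free entropy dimension \cite{Voi} is given by
\begin{equation}\label{eq:jung}
\delta_0(x)=\limsup_{\varepsilon\to0}\ \inf_{l,\delta}\ \limsup_{N\to\infty}\
\frac{\log p_\varepsilon(\Gamma_R(x;l,N,\delta))}{N^2|\log\varepsilon|}.
\end{equation}
A free semicircular $n$-tuple generates $L\ff_n$ and has $\delta_0=n$, \cite{Voi}.

\section{A Sard theorem with exponential constants}\label{sard}
This section takes place in Euclidean space. We write $v_n$ for the volume of the unit ball in $\rr^n$. Note that $v_{n+s}\leq v_nv_s$.

\begin{lemma}\label{bezout}
Let $G:\rr^D\to\rr^{D-l}$ and $f:\rr^D\to\rr^l$ be polynomial maps of degree at most $\Delta$. Let $S$ be the level set of $G$ at a regular value, and let $S_0\subseteq S$ be a compact set on which $|f|\leq\rho$. Then
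\[
\int_{S_0}|df_1\wedge\ldots\wedge df_l|\leq\Delta^D\rho^lv_l .
\]
\end{lemma}
\begin{proof}
By the area formula, the left side is the integral over $|t|\leq\rho$ of the number of points of $S_0\cap f^{-1}(t)$ at which the Jacobian of $f|_S$ is non-zero. Each such point is a non-degenerate solution of a system of $D$ equations of degree at most $\Delta$ in $D$ variables. By B\'ezout's theorem there are at most $\Delta^D$ of them.
\end{proof}

Let $P:\rr^n\times\rr^m\to\rr^k$ be a polynomial map of degree at most $d$, where $d\geq1$. Denote its partial derivatives at $(x,y)$ by $A=D_xP$ and $B=D_yP$, and their transposes by $A^t$ and $B^t$. Fix $L\geq1$, $\gamma>0$ and an integer $s\geq1$.

Let $Z\subseteq\rr^n$ be the set of $x$ for which there exist a point $y\in\rr^m$ and an $s$-dimensional subspace $\Lambda\subseteq\rr^k$ with
\begin{equation}\label{eq:crit}
\begin{gathered}
|x|\leq L,\qquad|y|\leq L,\qquad|P(x,y)|\leq\gamma,\\
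|A^t\lambda|\geq L^{-1}|\lambda|\quad\text{and}\quad|B^t\lambda|\leq\gamma|\lambda|\quad\text{for all }\lambda\in\Lambda .
\end{gathered}
\end{equation}
The set $Z$ is compact. The point of the next estimate is that the constant does not depend on the coefficients of $P$ and is only exponential in the dimensions.

\begin{theorem}\label{sardthm}
We have
\[
\vol(Z)\leq(20dL^2)^{2(n+m+k)}\,\gamma^s\,v_n .
\]
\end{theorem}
\begin{proof}
We may assume that $s\leq n$, since otherwise $Z$ is empty.

We first add cotangent variables. For a subset $I\subseteq\{1,\ldots,n\}$ with $s$ elements, let $W_I\subseteq\rr^n\times\rr^I$ be the compact set of pairs $(x,\xi)$ for which there exist $y$ and $\lambda$ with
\[
|x|,|y|\leq L,\quad|\lambda|\leq1,\quad|P(x,y)|\leq\gamma,\quad|B^t\lambda|\leq\gamma,\quad\xi=(A^t\lambda)_I .
\]
Let $x\in Z$, with $y$ and $\Lambda$ as in \eqref{eq:crit}. The fibre of $W_I$ over $x$ contains the image of the unit ball of $\Lambda$ under $\lambda\mapsto(A^t\lambda)_I$. All singular values of $A^t|_\Lambda$ are at least $L^{-1}$. By the Cauchy--Binet formula, the absolute values of its $s\times s$ minors therefore add up to at least $L^{-s}$. Fubini's theorem gives
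\begin{equation}\label{eq:lower}
L^{-s}v_s\vol(Z)\leq\sum_I\vol(W_I).
\end{equation}

Fix $I$. We next cover $W_I$ by a manifold of controlled degree. Regard $z=(x,\xi)$ and $w=(y,\lambda)$ as independent variables, and define the polynomial maps
\[
\pi=\gamma^{-1}P(x,y),\qquad\eta=\gamma^{-1}B^t\lambda,\qquad\zeta=\gamma^{-1}\big((A^t\lambda)_I-\xi\big).
\]
They have degree at most $d$. Put
\[
h(z,w)=|y|^2+|\lambda|^2+|\pi|^2+|\eta|^2+|\zeta|^2 .
\]
By the classical Sard theorem, the map $(z,w)\mapsto\nabla_wh$ has a regular value $c\in\rr^{m+k}$ with $|c|\leq1$. The level set $S=\{\nabla_wh=c\}$ is a manifold of dimension $n+s$, and its equations have degree at most $2d$.

Let $z\in W_I$. Since $h\geq|w|^2$, the function $w\mapsto h-c\cdot w$ attains its minimum, and the minimizer $w$ gives a point of $S$. By the definition of $W_I$ the minimum is at most $(L^2+3)+(L+1)$. At the minimizer we have $|c\cdot w|\leq\sqrt h\leq(h+1)/2$, and hence $h\leq2L^2+2L+9\leq16L^2$. Thus the compact set
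\[
S_0=\{(z,w)\in S\ :\ z\in W_I,\ h\leq16L^2\}
\]
projects onto $W_I$. Consequently
\begin{equation}\label{eq:area}
\vol(W_I)\leq\int_{S_0}|dx\wedge d\xi|,
\end{equation}
where $dx\wedge d\xi$ is the volume form of $\rr^n\times\rr^I$.

It remains to see that this form is small. The chain rule says that $\lambda\cdot dP=(A^t\lambda)\cdot dx+(B^t\lambda)\cdot dy$. In our notation this reads
\[
\xi\cdot dx_I=\gamma\,(\lambda\cdot d\pi-\zeta\cdot dx_I-\eta\cdot dy)-(A^t\lambda)_{I^c}\cdot dx_{I^c}.
\]
Put $\alpha=(\lambda,-\zeta,-\eta)$ and $\beta=(\pi,x_I,y)$. These maps have $k+s+m$ components. Taking the exterior derivative, we obtain
\[
\sum_{i\in I}d\xi_i\wedge dx_i\equiv\gamma\sum_jd\alpha_j\wedge d\beta_j
\]
modulo the ideal generated by the $dx_i$ with $i\notin I$. Raise both sides to the power $s$, divide by $s!$, and multiply by $\bigwedge_{i\notin I}dx_i$. The result is the identity
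\begin{equation}\label{eq:forms}
\pm\,dx\wedge d\xi=\gamma^s\sum_{|J|=s}\ \bigwedge_{i\notin I}dx_i\wedge\bigwedge_{j\in J}(d\alpha_j\wedge d\beta_j).
\end{equation}
The sum has at most $2^{k+s+m}$ terms. Each is the Jacobian of a polynomial map $(x_{I^c},\alpha_J,\beta_J)$ into $\rr^{n+s}$, whose norm on $S_0$ is at most $(|x|^2+h)^{1/2}\leq5L$. By \eqref{eq:area}, \eqref{eq:forms} and Lemma \ref{bezout},
\[
\vol(W_I)\leq\gamma^s\,2^{k+s+m}\,(2d)^{n+s+m+k}\,(5L)^{n+s}\,v_{n+s}.
\]
Insert this in \eqref{eq:lower}. There are at most $2^n$ subsets $I$, and we have $s\leq n$ and $v_{n+s}\leq v_nv_s$. The estimate follows.
\end{proof}

\section{On the derivations of a finite von Neumann algebra}\label{deriv}
Let $x=(x_1,\ldots,x_n)$ be a self-adjoint tuple which generates $M$ as a von Neumann algebra. Fix a system of relations $(y,P)$, with $A$, $B$, $q$ and $\sigma=\sigma(y,P)$ as in Section \ref{values}. Choose $R$ larger than the norms of all the $x_i$ and $y_j$.

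\subsection{The relations in a matrix model}
Since $P$ is self-adjoint, it defines a real polynomial map
\[
P:(M_N^{\sa})^n\times(M_N^{\sa})^m\to(M_N^{\sa})^k .
\]
Let $A(a,b)$ and $B(a,b)$ be its partial derivatives at $(a,b)$. Their complexifications are the matrices $\partial_xP$ and $\partial_yP$ evaluated at $(a,b)$, with entries in $M_N\otimes M_N^{\op}=\End(M_N)$. There is a constant $C_0\geq1$, independent of $N$, such that $\|A(a,b)\|\leq C_0$ whenever all the matrices have operator norm at most $R$.

\begin{lemma}\label{model}
Let $0<\sigma'<\sigma$. There is a $c>0$ with the following property. For every $\varepsilon>0$ there are $l$ and $\delta$ such that, for all $N$ and all $a\in\Gamma_R(x;l,N,\delta)$, we can find $b\in(M_N^{\sa})^m$ and a subspace $\Lambda\subseteq(M_N^{\sa})^k$ of dimension $\lceil\sigma'N^2\rceil$ satisfying $\|b_j\|\leq R$, $|P(a,b)|\leq\varepsilon$ and
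\[
|A(a,b)^t\lambda|\geq c|\lambda|,\qquad|B(a,b)^t\lambda|\leq C_0\varepsilon|\lambda|\qquad\text{for all }\lambda\in\Lambda .
\]
\end{lemma}
\begin{proof}
Since $\rk(qAA^*q)=\sigma$, we can choose $c>0$ so that the spectral projection $f$ of $qAA^*q$ for $[2c^2,\infty)$ has trace larger than $\sigma'$. Then $f\leq q$, so $B^*f=0$. Given $\varepsilon$, put
\[
H=AA^*-\varepsilon^{-2}BB^*\in M_k(\E).
\]
We have $fHf\geq2c^2f$. Hence $f$ has zero meet with the spectral projection of $H$ for $(-\infty,c^2]$. So the spectral projection of $H$ for $(c^2,\infty)$ has trace at least $\Tr(f)>\sigma'$.

For matrices $(a,b)$ of norm at most $R$, define the real symmetric operator $H(a,b)$ by the same formula. Its norm is bounded independently of $N$. The normalized trace of $\End(M_N)$ is $\tr\otimes\tr$. Hence the normalized sum $N^{-2}\sum\mu^j$ over the eigenvalues $\mu$ of $H(a,b)$ is a polynomial in the moments of $(a,b)$, and the same polynomial in the moments of $(x,y)$ gives $\Tr(H^j)$. The mass of an open interval is lower semicontinuous under weak convergence of measures. So there are $l'$ and $\delta'$ such that $H(a,b)$ has more than $\sigma'N^2$ eigenvalues above $c^2$ for all $N$ and all $(a,b)\in\Gamma_R(x,y;l',N,\delta')$. As $|P(a,b)|^2$ is a linear combination of moments, we can also arrange that $|P(a,b)|\leq\varepsilon$.

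Let $\Lambda$ be spanned by $\lceil\sigma'N^2\rceil$ of the corresponding eigenvectors. On $\Lambda$ we have
\[
c^2|\lambda|^2+\varepsilon^{-2}|B(a,b)^t\lambda|^2\leq|A(a,b)^t\lambda|^2\leq C_0^2|\lambda|^2,
\]
which gives both inequalities.

Finally, every sufficiently good microstate $a$ for $x$ extends to some $(a,b)$ in $\Gamma_R(x,y;l',N,\delta')$. This is the standard argument of \cite{Voi}. By Kaplansky's density theorem there are self-adjoint polynomials $Q_j$ with $\|Q_j(x)\|\leq R$ and with $Q_j(x)$ as close to $y_j$ in $L^2$ as we like. Put $b_j=\varphi(Q_j(a))$, where $\varphi$ is the truncation of $\rr$ to $[-R,R]$. Approximating $\varphi$ uniformly by polynomials on a bounded interval, we see that the moments of $(a,b)$ are close to those of $(x,Q(x))$ once $l$ is large and $\delta$ is small.
\end{proof}

\subsection{The free entropy dimension and the first Betti number}
We now combine the matrix model with the Sard theorem.

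\begin{theorem}\label{entropy}
If the self-adjoint tuple $x=(x_1,\ldots,x_n)$ generates $M$, then
\[
\delta_0(x)\leq\dim\Der_x\leq1-\beta_0^{(2)}(M)+\beta_1^{(2)}(M).
\]
\end{theorem}
\begin{proof}
By Lemma \ref{constraints} it suffices to show that $\delta_0(x)\leq n-\sigma$ for each system of relations. This is clear if $\sigma=0$. Otherwise let $0<\sigma'<\sigma$, and take $c$ from Lemma \ref{model}. Put
\[
L=\max\{c^{-1},\ R\sqrt{n+m}+1\}.
\]
Let $0<\varepsilon\leq(2C_0)^{-1}$ and $\gamma=2C_0\varepsilon$. Take $l$ and $\delta$ from Lemma \ref{model}, and write $\Gamma=\Gamma_R(x;l,N,\delta)$.

We apply Theorem \ref{sardthm}, with $s=\lceil\sigma'N^2\rceil$, to the polynomial map
\[
\widetilde P\big(a',(b,t)\big)=P(a'-\varepsilon t,\,b),\qquad a',t\in(M_N^{\sa})^n,\quad b\in(M_N^{\sa})^m .
\]
Here $a'$ plays the role of $x$, and $(b,t)$ that of $y$. Let $a'=a+\varepsilon t$ with $a\in\Gamma$ and $|t|\leq1$, and choose $b$ and $\Lambda$ for $a$ as in Lemma \ref{model}. The partial derivatives of $\widetilde P$ at $(a',(b,t))$ are $A(a,b)$ and $\big(B(a,b),-\varepsilon A(a,b)\big)$. Hence \eqref{eq:crit} holds. This shows that $Z$ contains the $\varepsilon$-neighbourhood of $\Gamma$.

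The three dimensions are $nN^2$, $(m+n)N^2$ and $kN^2$, and the degree of $\widetilde P$ is bounded by that of $P$. Comparing volumes, we obtain
\[
p_\varepsilon(\Gamma)\,\varepsilon^{nN^2}\leq C^{N^2}(2C_0\varepsilon)^{\sigma'N^2},
\]
with a constant $C$ which depends neither on $N$ nor on $\varepsilon$. By \eqref{eq:jung} we get $\delta_0(x)\leq n-\sigma'$. Now let $\sigma'$ tend to $\sigma$.
\end{proof}

\begin{corollary}\label{free}
Let $2\leq n<\infty$, and let $s_1,\ldots,s_n$ be free semicircular generators of $L\ff_n$. For any $\xi_1,\ldots,\xi_n\in\U$ there is a derivation $\partial:L\ff_n\to\U$ with $\partial s_i=\xi_i$. In particular the free difference quotients extend to $L\ff_n$, and
\[
\beta_1^{(2)}(L\ff_n)\geq n-1 .
\]
\end{corollary}
\begin{proof}
Since $\delta_0(s)=n$, the projection $e\in M_n(\E)$ of Lemma \ref{constraints} has trace $n$. So $e=1$.
\end{proof}

\section{A multiplicative character associated with two derivations}\label{char}
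From now on $M$ is a factor of type II$_1$. We use the description $K_2(M)=H_2(E(M),\zz)$, where $E(M)=[GL(M),GL(M)]$. Homology is computed with the bar complex, where $d[g|h]=[g]+[h]-[gh]$.

\subsection{The continuous characters}
We first record why the existing characters are of no help. Recall from \cite{Kar,Kaad} the exact sequence
\[
K_3^{\mathrm{top}}(M)\to K_2^{\rel}(M)\xrightarrow{\theta}K_2(M)\to K_2^{\mathrm{top}}(M)\xrightarrow{v}K_1^{\rel}(M).
\]

\begin{theorem}\label{cont}
The map $\theta:K_2^{\rel}(M)\to K_2(M)$ is an isomorphism, and every continuous cyclic $1$-cocycle vanishes on the image of $\ch^{\rel}$. In particular the Connes--Karoubi character of every continuous odd $2$-summable Fredholm module over $M$ vanishes on $K_2(M)$.
\end{theorem}
\begin{proof}
We have $K_3^{\mathrm{top}}(M)=0$ and $K_2^{\mathrm{top}}(M)\cong K_0(M)\cong\rr$. The map $\tau\circ\ch^{\rel}\circ v$ sends the loop $t\mapsto e^{2\pi itp}$ to $\pm2\pi i\,\tau(p)$. So $v$ is injective and $\theta$ is bijective.

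A continuous cyclic $1$-cocycle defines a bounded derivation $M\to M^*$. By Haagerup's theorem \cite{Haa}, every bounded derivation from a $C^*$-algebra into its dual is inner. So the cocycle has the form $(a,b)\mapsto\psi(ab-ba)$ with $\psi\in M^*$, and it is a coboundary.
\end{proof}

\subsection{Construction of the character}
The formula $(a\otimes b^{\op})^\flat=b\otimes a^{\op}$ defines a trace-preserving involutive $*$-anti-automorphism of $\E$, which extends to $\U$. For $\xi,\eta\in M_r(\U)$ we put
\[
\inner{\xi,\eta}=\sum_{i,j}\xi_{ij}^\flat\,\eta_{ji}\in\U .
\]
The bimodule structure of $\U$ makes $M_r(\U)$ a bimodule over $M_r(M)$, and
\begin{equation}\label{eq:tracial}
\inner{g\cdot\xi\cdot h,\eta}=\inner{\xi,h\cdot\eta\cdot g}\qquad\text{for }g,h\in M_r(M).
\end{equation}
We omit the dots from now on. Let $\partial,\partial':M_r(M)\to M_r(\U)$ be derivations, and define
\[
c_{\partial,\partial'}(g,h)=\inner{g^{-1}\partial g,\ \partial'h\,h^{-1}},\qquad g,h\in GL_r(M).
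\]

\begin{lemma}\label{cocycle}
The function $c_{\partial,\partial'}$ is a group $2$-cocycle. It is a coboundary if $\partial'$ is inner.
\end{lemma}
\begin{proof}
Put $\alpha(g)=g^{-1}\partial g$ and $\beta(h)=\partial'h\,h^{-1}$. Then
\[
\alpha(gh)=h^{-1}\alpha(g)h+\alpha(h),\qquad\beta(hk)=\beta(h)+h\beta(k)h^{-1}.
\]
By \eqref{eq:tracial}, both $c(g,h)+c(gh,k)$ and $c(g,hk)+c(h,k)$ are equal to
\[
\inner{\alpha(g),\beta(h)}+\inner{\alpha(g),h\beta(k)h^{-1}}+\inner{\alpha(h),\beta(k)}.
\]
If $\partial'h=h\xi-\xi h$, then $c(g,h)=f(gh)-f(g)-f(h)$ with $f(g)=\inner{\alpha(g),\xi}$.
\end{proof}

Two derivations $M\to\U$ extend entrywise to matrices, and the resulting cocycles are compatible with the inclusions $GL_r(M)\subseteq GL_{r+1}(M)$.

\begin{definition}
The \emph{character} of two derivations $\partial,\partial':M\to\U$ is the homomorphism $\chi_{\partial,\partial'}:K_2(M)\to\U$ obtained by evaluating $c_{\partial,\partial'}$ on $2$-cycles. The \emph{rank} of a class $z\in K_2(M)$ is
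\[
\rk(z)=\sup\ \rk\big(\chi_{\partial_i,\partial'_j}(z)\big)_{i,j},
\]
where the supremum is over all finite families of derivations $(\partial_i)$ and $(\partial'_j)$.
\end{definition}

The rank is subadditive, and $\rk(mz)=\rk(z)$ for all integers $m\neq0$. For $g,h\in GL_1(M)$ the matrix $(c_{\partial_i,\partial'_j}(g,h))_{i,j}$ is a column times a row, so its rank is at most one. Thus a chain with $l$ terms in $GL_1(M)$ contributes a matrix of rank at most $l$.

\subsection{The character on Loday symbols}
Recall that $K_2^{\sym}(M)$ is generated by the images of the maps $K_2(B)\to K_2(M_r(M))\cong K_2(M)$, where $B$ runs through the commutative unital $C^*$-subalgebras of the algebras $M_r(M)$.

\begin{theorem}\label{symbols}
Every character $\chi_{\partial,\partial'}$ vanishes on $K_2^{\sym}(M)$.
\end{theorem}
\begin{proof}
Such a subalgebra $B$ lies in a maximal abelian subalgebra, which is diffuse. After enlarging $r$, a class from $K_2(B)$ is therefore represented by a cycle $z$ in $GL_r(M)$ whose group elements all commute with a diffuse abelian von Neumann subalgebra of $M_r(M)$. Let $z$ have $l$ terms. Choose in this subalgebra projections $e_1,\ldots,e_p$ of equal trace with sum $1$.

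Put $\xi=\sum_ie_i\,\partial'e_i$. The derivation $\partial''h=\partial'h-(h\xi-\xi h)$ vanishes on each $e_i$, and $c_{\partial,\partial'}(z)=c_{\partial,\partial''}(z)$ by Lemma \ref{cocycle}. If $h$ commutes with the $e_i$, then so does $\eta=\partial''h\,h^{-1}$. So $\eta=\sum_ie_i\eta e_i$. Regard $\eta$ as a column in $\U^{r^2}$. Then this says that $\eta$ is fixed by the projection
\[
\sum_ie_i\otimes e_i^{\op}\in M_r(M)\bar\otimes M_r(M)^{\op}=M_{r^2}(\E),
\]
whose trace is $p(r/p)^2=r^2/p$. Hence each term of $c_{\partial,\partial''}(z)$ has rank at most $r^2/p$. We conclude that $\rk\chi_{\partial,\partial'}(z)\leq lr^2/p$ for every $p$, so $\chi_{\partial,\partial'}(z)=0$.
\end{proof}

\section{A calculation of the character}\label{calc}

\subsection{Classes defined by products of commutators}
We write $[u,v]=uvu^{-1}v^{-1}$. The following result goes back to M. Broise, \cite{Bro}. We include a proof, since the uniform bound is essential.

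\begin{lemma}\label{eight}
Every unitary in a II$_1$ factor is a product of eight commutators of unitaries.
\end{lemma}
\begin{proof}
Say that a unitary $u$ lives on a projection $p$ if $u=pup+1-p$. A unitary living on $p$ lies in a maximal abelian subalgebra containing $p$. So it is a product of two unitaries living on subprojections of $p$ of half the trace. It therefore suffices to write a unitary $u_1$, living on a projection $p_1$ of trace $1/2$, as a product of four commutators.

Extend $p_1$ to a sequence of orthogonal projections $p_j$ of trace $2^{-j}$. Given $u_j$ living on $p_j$, write $u_j=u'u''$ as above. Choose unitaries $w',w''$ living on $p_j+p_{j+1}$ such that $w'u'w'^*$ and $w''u''w''^*$ live on $p_{j+1}$. Let $u_{j+1}=w'u'w'^*\,w''u''w''^*$. Then
\[
u_ju_{j+1}^*=\big(u'[u'',w'']u'^*\big)\,[u',w']
\]
is a product of two commutators of unitaries living on $p_j+p_{j+1}$. For odd $j$ these projections are mutually orthogonal. So the strongly convergent product of the $u_ju_{j+1}^*$ over odd $j$ is a product of two commutators. The same holds for even $j$. The product of these two unitaries is $u_1$.
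\end{proof}

In particular the unitary group $U(M)$ is contained in $E(M)$. Let $u=(u_1,\ldots,u_{2g})$ be unitaries. Put $\kappa_l=[u_{2l-1},u_{2l}]$ and $w_l=\kappa_1\cdots\kappa_l$. Define the $2$-chain
\[
\begin{split}
S(u)={}&\sum_{l=1}^g\big([u_{2l-1}|u_{2l}]-[\kappa_lu_{2l}|u_{2l-1}]-[\kappa_l|u_{2l}]\big)\\
&+\sum_{l=2}^g[w_{l-1}|\kappa_l].
\end{split}
\]
It has $4g-1$ terms, and $dS(u)=-[w_g]$. By Lemma \ref{eight} we can choose a tuple $u'$ of sixteen unitaries with the same product of commutators $w_g$. The chain $S(u')$ has $31$ terms, and we obtain a class
\[
\{u\}=S(u)-S(u')\in K_2(M).
\]
It depends on the choice of $u'$, but our estimates hold for every choice.

\subsection{The leading term of the character}
Let $x=(x_1,\ldots,x_r)$ be a self-adjoint tuple in $M$, with $r=2g$. For $t\in\rr$ consider the Cayley transforms
\[
u_j(t)=(1+itx_j)(1-itx_j)^{-1}.
\]
Let $J\in M_r(\rr)$ be the standard symplectic matrix, whose non-zero entries are $J_{2l-1,2l}=1$ and $J_{2l,2l-1}=-1$.

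\begin{lemma}\label{leading}
There is a norm continuous map $\Xi:\rr\to M_r(\E)$ with $\Xi(0)=J$ such that, for all derivations $\partial$ and $\partial'$,
\[
c_{\partial,\partial'}\big(S(u(t))\big)=-4t^2\sum_{j,k}(\partial x_j)^\flat\,\Xi_{jk}(t)\,\partial'x_k .
\]
\end{lemma}
\begin{proof}
We have $\partial u_j=2it\,(1-itx_j)^{-1}\,\partial x_j\,(1-itx_j)^{-1}$. Let $w$ be a word in the $u_j^{\pm1}$, and let $\epsilon_j(w)$ be the exponent sum of $u_j$ in $w$. By the Leibniz rule, each of $w^{-1}\partial w$ and $\partial w\,w^{-1}$ has the form
\[
2it\sum_jC_j(t)\,\partial x_j .
\]
Here $C_j(t)\in\E$ is norm continuous in $t$ and independent of $\partial$, and $C_j(0)=\epsilon_j(w)$. So a term $[w|w']$ contributes an expression of the required form, whose matrix at $t=0$ is $(\epsilon_j(w)\epsilon_k(w'))_{j,k}$.

The words $\kappa_l$ have zero exponent sums. Hence only the terms $[u_{2l-1}|u_{2l}]$ and $-[\kappa_lu_{2l}|u_{2l-1}]$ contribute at $t=0$, and they add up to $J$.
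\end{proof}

We must make sure that $J$ has large rank on the module $\Der_x$. This can be arranged by reordering the tuple.

\begin{lemma}\label{matching}
Let $e\in M_r(\E)$ be a projection of trace $d$. There is a conjugate $J'$ of $J$ by a permutation matrix such that
\[
\rk(eJ'e)\geq\frac{d^2-d}{r-1}.
\]
\end{lemma}
\begin{proof}
Since $\|eJ'e\|\leq1$, its rank is at least
\[
\Tr(eJ'eJ'^*)=\sum_{i,j,k,l}\tau(e_{ij}e_{kl})J'_{jk}J'_{il}.
\]
We average over all permutations. Two distinct indices are paired by $J'$ with probability $1/(r-1)$, and different pairs have independent signs. So the mean of $J'_{jk}J'_{il}$ is $(\delta_{ij}\delta_{kl}-\delta_{ik}\delta_{jl})/(r-1)$. The mean of the trace is therefore
\[
\frac1{r-1}\Big(\tau\big(({\textstyle\sum_i}e_{ii})^2\big)-\sum_{i,j}\tau(e_{ij}e_{ij})\Big).
\]
By the Cauchy--Schwarz inequality the first term in the bracket is at least $d^2$, and the second has modulus at most $\sum_{i,j}\tau(e_{ij}^*e_{ij})=d$.
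\end{proof}

\begin{theorem}\label{large}
Let $d=\dim\Der_x$. After a reordering of the tuple $x$ we have, for all small $t\neq0$,
\[
\rk\{u(t)\}\geq\frac{d^2-d}{r-1}-32 .
\]
\end{theorem}
\begin{proof}
Write $\Der_x=e\,\U^r$ as in Lemma \ref{constraints}. By Lemma \ref{matching} we may order $x$ so that $\rk(eJe)\geq(d^2-d)/(r-1)$. Choose derivations $\partial'_1,\ldots,\partial'_r$ with $\partial'_kx_j=e_{jk}$, and define
\[
\partial_i(a)=\big((\partial'_i(a^*))^*\big)^\flat .
\]
The map $\xi\mapsto(\xi^*)^\flat$ is a conjugate-linear automorphism of $\U$ which sends $a\otimes b^{\op}$ to $b^*\otimes(a^*)^{\op}$. It follows that $\partial_i$ is a derivation. It satisfies $(\partial_ix_j)^\flat=e_{ji}^*=e_{ij}$. By Lemma \ref{leading},
\[
\Big(c_{\partial_i,\partial'_k}\big(S(u(t))\big)\Big)_{i,k}=-4t^2\,e\,\Xi(t)\,e .
\]
By lower semicontinuity, this matrix has rank at least $\rk(eJe)-1$ for small $t\neq0$. The chain $S(u')$ contributes a matrix of rank at most $31$.
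\end{proof}

\subsection{The second $K$-group of a factor with positive Betti number}
To make the bound in Theorem \ref{large} positive we pass to a corner. For every $m$ we can write $M=M_m(\cc)\otimes Q$ with a II$_1$ factor $Q$. Fix an orthonormal basis $(h_\alpha)$ of $M_m(\cc)$ consisting of self-adjoint matrices. A self-adjoint $n$-tuple $x$ in $M$ has an expansion $x_i=\sum_\alpha h_\alpha\otimes x_{i\alpha}$. This gives a self-adjoint tuple $x'=(x_{i\alpha})$ of length $nm^2$ in $Q$.

The next lemma is a finite form of the compression formula of \cite{CS}. We add subscripts to indicate the factor with respect to which $\E$ and $\U$ are formed.

\begin{lemma}\label{corner}
With the left side computed for $Q$ and the right side for $M$, we have
\[
\dim\Der_{x'}\geq m^2(\dim\Der_x-1).
\]
\end{lemma}
\begin{proof}
We have $\U_M=\End(M_m(\cc))\otimes\U_Q=M_{m^2}(\U_Q)$. As an $M$-bimodule this is the direct sum of its $m^2$ columns, each of which is a copy of $M_m(\cc)\otimes\U_Q$. A derivation from $M$ to $M_m(\cc)\otimes\U_Q$ which vanishes on $M_m(\cc)$ has the form $1\otimes\partial_0$, where $\partial_0:Q\to\U_Q$ is a derivation.

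Write $\Der_{x'}=e'\,\U_Q^{nm^2}$. It follows that the values on $x$ of the derivations $M\to\U_M$ vanishing on $M_m(\cc)$ lie in $e'\,\U_M^n$, where $e'$ is now regarded as an element of $M_n(\E_M)$. This module has dimension $m^{-2}\dim\Der_{x'}$.

Every derivation is inner on $M_m(\cc)$, so it is the sum of one of these and an inner derivation. The values of the inner derivations on $x$ form the module generated by the single column $(x_i\otimes1-1\otimes x_i^{\op})_i$, which has dimension at most one.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $M$ be a II$_1$ factor with $\beta_1^{(2)}(M)>0$. Then the image of $H_2(U(M),\zz)$ in $K_2(M)/K_2^{\sym}(M)$ has infinite rank.
\end{theorem}
\begin{proof}
By \eqref{eq:delta} there is a self-adjoint $n$-tuple $x$ with $\dim\Der_x=1+\beta$, where $\beta>0$. Let $m$ be even with $\beta m^2\geq1$, and write $M=M_m(\cc)\otimes Q$. The tuple $x'$ has even length $r=2g=nm^2$, and $d=\dim\Der_{x'}\geq\beta m^2$ by Lemma \ref{corner}. Theorem \ref{large}, applied to $Q$, gives unitaries $u_1,\ldots,u_{2g}\in Q$ with
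\[
\rk\{u_1,\ldots,u_{2g}\}\geq\frac{\beta^2m^2-\beta}{n}-32 .
\]
Given $p\geq1$, we choose $m$ so large that the right side is at least $66\cdot4^p$.

Put $z_0=0$ and $z_l=\{u_1,\ldots,u_{2l}\}\in K_2(Q)$ for $1\leq l\leq g$. The difference $z_l-z_{l-1}$ is represented by a cycle with at most $4+31+31=66$ terms. So consecutive ranks differ by at most $66$. Hence we can find classes $y_1,\ldots,y_p$ among the $z_l$ with
\[
66\cdot4^i\leq\rk(y_i)\leq66\,(4^i+1).
\]
Each $\rk(y_i)$ exceeds the sum of the preceding ones. Since the rank is subadditive and unchanged by non-zero integer multiples, every non-trivial integral combination of $y_1,\ldots,y_p$ has positive rank. By Theorem \ref{symbols} it does not lie in $K_2^{\sym}(Q)$.

The Morita isomorphism $K_2(M)\cong K_2(Q)$ carries $K_2^{\sym}(M)$ into $K_2^{\sym}(Q)$. Its inverse carries the $y_i$ into the image of $H_2(U(M),\zz)$, by way of the embedding $u\mapsto\operatorname{diag}(u,1,\ldots,1)$ of $U(Q)$ in $U(M)$. Since $p$ was arbitrary, the theorem follows.
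\end{proof}

\begin{corollary}
Let $M$ be a II$_1$ factor generated by a finite self-adjoint tuple $x$ with $\delta_0(x)>1$, for instance $M=L\ff_n$ with $2\leq n<\infty$. Then the groups
\[
K_2^{\rel}(M)\cong K_2(M),\qquad K_2(M)/K_2^{\sym}(M),\qquad H_2(U(M),\zz)
\]
all have infinite rank, while every continuous cyclic cocycle pairs trivially with $K_2^{\rel}(M)$.
\end{corollary}
\begin{proof}
Theorem \ref{entropy} gives $\beta_1^{(2)}(M)>0$. Now apply Theorem \ref{main} and Theorem \ref{cont}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Berb} S. K. Berberian, \emph{The maximal ring of quotients of a finite von Neumann algebra}, Rocky Mountain J. Math. 12 (1982).

\bibitem{BCG} P. Biane, M. Capitaine and A. Guionnet, \emph{Large deviation bounds for matrix Brownian motion}, Invent. Math. 152 (2003).

\bibitem{Bro} M. Broise, \emph{Commutateurs dans le groupe unitaire d'un facteur}, J. Math. Pures Appl. 46 (1967).

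\bibitem{CK} A. Connes and M. Karoubi, \emph{Caract\`ere multiplicatif d'un module de Fredholm}, $K$-Theory 2 (1988).

\bibitem{CS} A. Connes and D. Shlyakhtenko, \emph{$L^2$-homology for von Neumann algebras}, J. reine angew. Math. 586 (2005).

\bib\bibitem{FH} T. Fack and P. de la Harpe, \emph{Sommes de commutateurs dans les alg\`ebres de von Neumann finies continues}, Ann. Inst. Fourier 30 (1980).

\bibitem{Gol} W. M. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).

\bibitem{Haa} U. Haagerup, \emph{All nuclear $C^*$-algebras are amenable}, Invent. Math. 74 (1983).

\bibitem{HM} P. de la Harpe and D. McDuff, \emph{Acyclic groups of automorphisms}, Comment. Math. Helv. 58 (1983).

\bibitem{HJK} B. Hayes, D. Jekel and S. Kunnawalkam Elayavalli, \emph{Vanishing first cohomology and strong $1$-boundedness for von Neumann algebras}, J. Noncommut. Geom. 18 (2024).

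\bibitem{Jung1} K. Jung, \emph{A free entropy dimension lemma}, Proc. Amer. Math. Soc. 131 (2003).

\bibitem{Jung2} K. Jung, \emph{The rank theorem and $L^2$-invariants in free entropy: global upper bounds}, preprint, 2016.

\bibitem{Kaad} J. Kaad, \emph{A calculation of the multiplicative character}, arXiv:0903.3540.

\bibitem{Kar} M. Karoubi, \emph{Homologie cyclique et $K$-th\'eorie}, Ast\'erisque 149 (1987).

\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{Luck} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{LR} W. L\"uck and M. R{\o}rdam, \emph{Algebraic $K$-theory of von Neumann algebras}, $K$-Theory 7 (1993).

\bibitem{OAI} OpenAI, \emph{An isomorphism of the free group factors}, preprint, September 2026.

\bibitem{PV} S. Popa and S. Vaes, \emph{Vanishing of the first continuous $L^2$-cohomology for II$_1$ factors}, Int. Math. Res. Not. (2015).

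\bibitem{Ros} J. Rosenberg, \emph{Comparison between algebraic and topological $K$-theory for Banach algebras and $C^*$-algebras}, in Handbook of $K$-theory, Springer, 2005.

\bibitem{Shl} D. Shlyakhtenko, \emph{Von Neumann algebras of sofic groups with $\beta_1^{(2)}=0$ are strongly $1$-bounded}, J. Operator Theory 85 (2021).

\bibitem{Thom} A. Thom, \emph{$L^2$-cohomology for von Neumann algebras}, Geom. Funct. Anal. 18 (2008).

\bibitem{Voi} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory III: the absence of Cartan subalgebras}, Geom. Funct. Anal. 6 (1996).

\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}
\end{document}
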